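# Formal rigidity of singular holomorphic foliations without genericity assumptions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\omega$ define a germ of codimension one holomorphic foliation on $(\mathbb C^n,0)$. We prove that every germ formally equivalent to it is analytically equivalent to it, unless $\omega/\sqrt H$ is closed for some formal series $H$. The square root cannot be omitted. In dimension two, the conclusion holds unconditionally for all dicritical germs and all germs that are not of second type. For the corresponding plane vector fields, every formal conjugacy converges.

## 1. Introduction

A germ of singular codimension one foliation $\mathcal F$ on $(\mathbb C^n,0)$ is given by a holomorphic 1-form $\omega$ with $\omega\wedge d\omega=0$ and $\omega(0)=0$, whose zero set has codimension at least two. Let $\mathcal G$ be another such germ, given by $\eta$. A *formal equivalence* from $\mathcal F$ to $\mathcal G$ is a formal diffeomorphism $\hat\Phi$ with $\hat\Phi^*\eta=\text{unit}\cdot\omega$. We call $\mathcal F$ *rigid* if every $\mathcal G$ formally equivalent to $\mathcal F$ is analytically equivalent to it.

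Saddles and saddle-nodes need not be rigid, because of small divisors and the Martinet–Ramis moduli [MR1, MR2]. The rigidity problem asks how far this failure extends among degenerate singularities.

### Previous results

In the plane, rigidity is known in the following cases.

* Cerveau and Moussu [CM] treated nilpotent generalized cusps with non-exceptional projective holonomy. Other nilpotent types were studied in [Me, BMS, SZ].
* Voronin [V] and Ortiz-Bobadilla, Rosales-González and Voronin [ORV1, ORV2] treated *generic* non-dicritical and *generic* dicritical germs of a given multiplicity, both as foliations and as vector fields.
* Le Floch [LF] proved a generic rigidity theorem that allows longer reductions. It rests on non-solvable holonomy.
* Calsamiglia [C] treated dicritical germs that become regular after one blow-up.
* Fernández-Sánchez and Mozo-Fernández [FM] treated nilpotent germs with a Poincaré–Dulac point in their reduction.

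These results assume genericity or a special reduction tree. To my knowledge, the problem was open for general dicritical germs, for germs with arbitrary saddle-nodes in their reduction, and for general non-integrable germs.

### New results

A *quadratic integrating factor* of $\omega$ is a formal power series $H\ne0$ such that
$$2H\,d\omega=dH\wedge\omega .$$
This says that $\omega/\sqrt H$ is closed. The square of a formal integrating factor is an example.

A *saddle* is a singular point whose eigenvalue ratio is a negative real number. Call a plane germ $\mathcal F$ **exceptional** if it satisfies *all three* of the following conditions.

* **(E1)** It is non-dicritical. Every singular point of its minimal reduction is a saddle, or a saddle-node whose weak separatrix is not contained in the exceptional divisor.
* **(E2)** It has a quadratic integrating factor.
* **(E3)** In the holonomy group of each component of the exceptional divisor, the elements tangent to the identity form a cyclic, possibly trivial, group.

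**Theorem A.** *Let $\mathcal F$ be a non-exceptional germ on $(\mathbb C^2,0)$. Let $\hat\Phi$ be a formal equivalence from $\mathcal F$ to a holomorphic germ $\mathcal G$, generated by a vector field $Y$ with an isolated zero. Then*
$$\hat\Phi(p)=\exp(\hat s(p)Y)(\Phi(p)),$$
*where $\Phi$ is an analytic equivalence and $\hat s$ is a formal series with $\hat s(0)=0$.*

*In particular, every dicritical germ is rigid. So is every germ that is not of second type, that is, whose reduction has a saddle-node with weak separatrix in the divisor.*

By truncating $\hat s$, one can give $\Phi$ the same jet as $\hat\Phi$ to any prescribed order. Taking $\mathcal G=\mathcal F$ shows that every formal symmetry is analytic modulo the formal flow. This answers Problem 1 of Cerveau and Lins Neto [CL] for all non-exceptional plane germs.

**Theorem B.** *Let $X$ be a holomorphic vector field on $(\mathbb C^2,0)$ with an isolated zero and non-exceptional foliation. If $\hat f$ is a formal series and $X\hat f$ converges, then $\hat f$ converges. Every formal diffeomorphism conjugating $X$ to a holomorphic vector field converges.*

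**Theorem C.** *For every $n\ge2$, a germ of codimension one foliation on $(\mathbb C^n,0)$ without a quadratic integrating factor is rigid.*

Section 7 gives a non-rigid germ with no formal integrating factor, so "quadratic" cannot be dropped. We do not decide which exceptional germs are rigid. That question contains the small divisor problem.

### Method

The starting point is the idea of [FM] that rigidity can come from one singular point on the divisor, even when the holonomy group does not provide it. It is then spread by conjugacies that preserve a fibration having the divisor as a fibre.

A Poincaré–Dulac point resolves into a saddle-node at a corner. We show that every corner saddle-node forces convergence (Lemma 3), and that fibred conjugacies carry convergence across every reduced singularity (Lemma 2). Artin approximation then replaces the global fibration of [FM], which is not available in general (Section 4).

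The passage from a circle to a disc in Lemma 2 follows Diaw and Loray [DL]. The gluing in Section 5 is modelled on Mattei and Moussu [MM].

## 2. Preliminaries

### 2.1 Classical tools

**Artin approximation** [A]. A formal solution $\hat w(p)$, with $\hat w(0)=0$, of a system of analytic equations $R(p,w)=0$ can be approximated to any order by convergent solutions.

**Reduced singularities** [MM, MR1, IY].

* Every reduced singularity has a formal integrating factor, by the formal normal forms.
* A saddle-node has an analytic coordinate $x$ and a generator $Z$ with $Z(x)=x^\nu$, $\nu\ge2$. The curve $\{x=0\}$ is its strong separatrix.
* Consider a separatrix with non-zero eigenvalue. Its holonomy has finite order if and only if the foliation has a first integral $x^py^q$, with $p,q$ coprime and positive, in some analytic coordinates. We then call the singular point *finite*.

**Summability** [B]. Suppose that holomorphic functions on sectors covering a punctured disc have a common asymptotic expansion, and that their consecutive differences are exponentially small of order $k$. Then the expansions are Gevrey of order $1/k$ (Ramis–Sibuya). On a sector of opening greater than $\pi/k$, such an expansion determines the function, which is its $k$-sum. A series that is $k$-summable for two different values of $k$ converges (Ramis).

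### 2.2 Flows

Let $Z$ be a holomorphic vector field, $P$ a map germ, and $s$ a function vanishing at the base point. We allow $P$ and $s$ to be formal. Put
$$[s]_ZP:\ p\longmapsto \exp(s(p)Z)(P(p)).$$
Then $[s]_Z[s']_ZP=[s+s']_ZP$. Multiplying $Z$ by a unit changes $s$ by an analytic substitution.

If $Z$ is tangent to $\mathcal G$, then $P$ and $[s]_ZP$ pull $\eta$ back to the same form up to a unit. If $Z$ also vanishes at the image of the base point, they have the same linear part.

### 2.3 A prepared reduction

Let $X$ generate the plane germ $\mathcal F$. Choose a non-trivial composition of point blow-ups $\pi:(M,D)\to(\mathbb C^2,0)$ with the following properties.

* **(R1)** All singular points are reduced. The non-invariant components of $D$ are everywhere transverse to the foliation.
* **(R2)** The strong separatrix of each saddle-node lies in $D$.
* **(R3)** The ideal generated by the components of $X$ pulls back to a locally principal ideal $(\delta)$.
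* **(R4)** If (E1) fails, then $D$ has a non-invariant component or a singular corner that is not a saddle.

Properties (R1) and (R3) are standard. Blowing up a saddle-node gives a saddle-node on the strict transform of the weak separatrix, and its strong separatrix is the new component. Blowing up a point with eigenvalues $(\lambda_1,\lambda_2)$ gives points with eigenvalues $(\lambda_1,\lambda_2-\lambda_1)$ and $(\lambda_1-\lambda_2,\lambda_2)$. So if the ratio is non-real or positive irrational, finitely many blow-ups produce a corner with such a ratio. This gives (R2) and (R4). All four properties persist under further blow-ups.

Near $m\in D$ write $\pi^*X=eX_m$. Here $X_m$ is a local generator of the lifted foliation, and $e$ is meromorphic with divisor supported in $D$. At each singular point we fix coordinates and a generator such that
$$\{x=0\}\subset D\subset\{xy=0\},\qquad X_m(x)=x^\nu,\quad \nu\ge1. \tag{1}$$
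The eigenvalue along $\{x=0\}$ is non-zero.

### 2.4 Transversely formal functions

Let $I$ be the ideal sheaf of $D$, and put $\hat{\mathcal O}=\varprojlim\mathcal O_M/I^k$ (see [MS]). Along a branch $\{x=0\}$ of $D$, a section is a series $\sum f_j(y)x^j$ whose coefficients are holomorphic on a common domain. At a corner, a section is a formal series that has such an expansion along both branches. We use two facts.

* **(F1)** The global sections of $\hat{\mathcal O}$ are the series $\hat f\circ\pi$, with $\hat f$ a formal series on $(\mathbb C^2,0)$. This is the theorem on formal functions.
* **(F2)** Suppose $\sum f_j(y)x^j$ is defined near $\{|y|\le r\}$ and converges at every point of $\{x=0,\ |y|=r\}$. Then it converges at the origin. Indeed $|f_j|\le CR^j$ on the circle, and hence on the disc.

## 3. Convergence at one point implies convergence everywhere

Until the end of Section 5, $\mathcal F$ is an arbitrary plane germ. We treat two problems together.

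**Problem A.** We are given $\hat\Phi$ and $Y$ as in Theorem A. Fix an integer $\ell$ that is large compared with the numbers $\nu$ and with the orders of $e$ and $\delta$ along $D$.

Pull $\mathcal G$ back by a high jet of $\hat\Phi$, and multiply $Y$ by a unit. We may then assume that $\hat\Phi-\mathrm{id}$ and $Y-X$ vanish to as high an order as we wish. In particular, the components of $X$ and of $Y$ generate the same ideal.

Each blow-up loses a bounded order of contact. So $\hat\Phi$ lifts to a transversely formal map $\tilde\Phi$, and
$$\tilde\Phi\equiv\mathrm{id},\qquad Y_m:=\pi^*Y/e\equiv X_m\pmod{I^\ell}.$$
The two lifted foliations therefore have the same invariant components and singular points. In the coordinates (1), $Y_m(x)=x^\nu\cdot\text{unit}$.

Call $m\in D$ **good** if $[\hat t]_{Y_m}\tilde\Phi$ converges at $m$ for some germ $\hat t\in I\hat{\mathcal O}_m$. Subtracting a holomorphic truncation from $\hat t$, we can then take $\hat t\in I^\ell\hat{\mathcal O}_m$.

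**Problem B.** We are given $\hat f$ with $X\hat f$ convergent. Put $\tilde f=\hat f\circ\pi$. Then $\beta_m=X_m\tilde f$ is both meromorphic and a formal power series, so it is holomorphic. Call $m$ **good** if $\tilde f$ converges at $m$.

In both problems the good points form an open subset of $D$.

Let $m$ be a regular point, and let $u$ be a submersive first integral of $X_m$ with $u(m)=0$. Define the *transverse series* $\hat\varphi_m$ by
$$\text{(A)}\quad u'\circ\tilde\Phi=\hat\varphi_m(u),\qquad\qquad \text{(B)}\quad \tilde f=f_0+\hat\varphi_m(u).$$
Here $u'$ is a submersive first integral of $Y_m$ vanishing at $m$, and $f_0$ is a holomorphic solution of $X_mf_0=\beta_m$.

We regard $\hat\varphi_m$ as a formal function on a transversal. It is well defined up to the following *ambiguity*: left composition with a convergent diffeomorphism in Problem A, and addition of a convergent series in Problem B.

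**Lemma 1.** *A regular point $m$ is good if and only if $\hat\varphi_m$ converges. Every point of a non-invariant component is good. On an invariant component with its singular points and corners removed, holonomy preserves the transverse series up to the ambiguity. Hence all or none of those points are good.*

*Proof.* The first assertion is clear in Problem B. In Problem A, the flow of $Y_m$ preserves $u'$, which gives one implication. For the other, take coordinates $(u',v')$ with $Y_m=\partial_{v'}$, and put $\hat t=v'-v'\circ\tilde\Phi$. Then $[\hat t]_{Y_m}\tilde\Phi=(\hat\varphi_m(u),v')$.

On a non-invariant component, $u$ is a coordinate, $\tilde\Phi$ is the identity and $\tilde f$ is constant. Restricting (A) or (B) to that component shows that $\hat\varphi_m$ converges.

On an invariant component, (A) and (B) are identities between transversely formal functions, so they hold along the whole plaque of a flow box. A chain of flow boxes gives the last assertions. ∎

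### The fibred conjugacy

Consider Problem A at a singular point $m$, in the coordinates (1). We have
$$x(\exp(tY_m)(q))=x(q)+x(q)^\nu U(t,q),$$
where $U$ is holomorphic, $U(0,q)=0$ and $\partial_tU(0,q)\neq0$. By the implicit function theorem, the equation
$$U(\hat t,\tilde\Phi)=\frac{x-x\circ\tilde\Phi}{(x\circ\tilde\Phi)^\nu}$$
has a solution $\hat t\in I^{\ell-\nu}\hat{\mathcal O}_m$. Therefore
$$[\hat t]_{Y_m}\tilde\Phi=(x,\hat\psi(x,y)),\qquad \hat\psi\equiv y \pmod{I^{\ell-\nu}}. \tag{2}$$

**Lemma 2.** *Let $m$ be a singular point and $S$ a branch of $D$ at $m$. If the points of $S\setminus\{m\}$ near $m$ are good, then $m$ is good.*

*Proof.* In Problem B this is (F2). In Problem A it suffices, by (F2), to show that $\hat\psi$ converges at each nearby point $m'\in S\setminus\{m\}$. At such a point
$$u'(x,\hat\psi)=\hat\varphi_{m'}(u),$$
and the right side converges.

If $S=\{y=0\}$, then $\partial_yu'(m')\ne0$, and the implicit function theorem applies.

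If $S=\{x=0\}$, then $\partial_xu'$ and $Y_m(y)$ are units at $m'$. The equation $Y_mu'=0$ gives $\partial_yu'=x^\nu\cdot\text{unit}$. Hence
$$u'(x,y+w)-u'(x,y)=x^\nu K(x,y,w),$$
with $K(x,y,0)=0$ and $\partial_wK\ne0$. So $K(x,y,\hat\psi-y)$ converges, and the implicit function theorem applies again. ∎

**Lemma 3.** *A singular corner $m$ that is not a saddle is good.*

*Proof.* We have $X_m=x^\nu\partial_x+yg(x,y)\partial_y$ with $\lambda=g(0,0)\ne0$. Either $\nu\ge2$, or $\nu=1$ and $\lambda\notin\mathbb R_{\le0}$.

Choose $\zeta$ with $\operatorname{Re}(\zeta\lambda)>0$, and a small $x_0\ne0$. If $\nu=1$, require also $\operatorname{Re}\zeta>0$. If $\nu\geq2$, require $\zeta x_0^{\nu-1}>0$. The solution $x_\tau$ of $\dot x=-\zeta x^\nu$ starting at $x_0$ then stays small and tends to $0$ as $\tau\to+\infty$.

Over this path the leaves satisfy $\dot y=-\zeta gy$. So the holonomy $T_\tau$ from $\{x=x_0\}$ to $\{x=x_\tau\}$ is defined and injective on a fixed disc, and
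$$|T_\tau(y)|\le e^{-c\tau}|y|\qquad\text{for some }c>0.$$

*Problem A.* The holonomy $T'_\tau$ of $Y_m$ over the same path has the same properties. Write the series in (2) as $\hat\psi=y+\sum_{j\ge2}\psi_j(x)y^j$. Each $\psi_j$ is holomorphic at $x=0$. As series in $y$,
$$\hat\psi(x_\tau,T_\tau(y))=T'_\tau(\hat\psi(x_0,y)).$$
Thus $T_\tau$ and $T'_\tau$ have the same multiplier $\mu_\tau$, and $\mu_\tau\to0$. Put $K_\tau=T_\tau/\mu_\tau$ and $L_\tau=T'_\tau/\mu_\tau$. Then
$$K_\tau+\sum_{j\ge2}\psi_j(x_\tau)\,\mu_\tau^{j-1}K_\tau^{\,j}=L_\tau\circ\hat\psi(x_0,\cdot).$$
The maps $K_\tau$ and $L_\tau$ are normalized univalent functions on a fixed disc. By Koebe's theorem, they converge along a subsequence to univalent functions $K$ and $L$. Taking the limit coefficient by coefficient gives $K=L\circ\hat\psi(x_0,\cdot)$. So $\hat\psi(x_0,\cdot)$ converges.

*Problem B.* Write $\tilde f=\sum f_j(x)y^j$. Integrating $X_m\tilde f=\beta_m$ gives
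$$\sum_{j\ge1}f_j(x_\tau)T_\tau(y)^j-\sum_{j\ge1}f_j(x_0)y^j
=-\zeta\int_0^\tau\big(\beta_m(x_\sigma,T_\sigma(y))-\beta_m(x_\sigma,0)\big)\,d\sigma .$$
As $\tau\to\infty$, the first sum tends to $0$ coefficientwise, and the integral converges uniformly on the disc. So $\tilde f(x_0,\cdot)$ converges.

In both problems $(x_0,0)$ is good. Lemmas 1 and 2 show that $m$ is good. ∎

**Proposition 4.** *Either every point of $D$ is good, or none is. If (E1) fails, every point is good.*

*Proof.* A regular corner lies on a non-invariant component, so it is good. By openness and Lemmas 1 and 2, a component containing a good point consists of good points. Since $D$ is connected, the first assertion follows. The second follows from (R4) and Lemmas 1 and 3. ∎

## 4. From local to global convergence

**Proposition 5.** *Suppose every point of $D$ is good. In Problem A, the conclusion of Theorem A holds. In Problem B, $\hat f$ converges.*

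*Proof.* In Problem B, $\tilde f$ is holomorphic near $D$, and it descends by Hartogs' theorem. We turn to Problem A.

*Step 1: local models.* Cover $D$ by finitely many open sets carrying local generators $Y_i$ and holomorphic maps $\Phi_i$ such that $\tilde\Phi=[\hat t_i]_{Y_i}\Phi_i$, with $\hat t_i\in I^\ell\hat{\mathcal O}$. Put $P_i=\pi\circ\Phi_i$.

Flowing from $q$ for time $t$ along $Y_i$ is the same as flowing along $\pi^*Y=eY_i$ for time
$$s=t\int_0^1\frac{d\theta}{e(\exp(\theta tY_i)(q))}.$$
For $q=\Phi_i$ and $t=\hat t_i$, the denominator is $e$ times a unit. Since $\ell$ is large, we obtain
$$\hat\Phi\circ\pi=[\hat s_i]_YP_i,\qquad \hat s_i\in I\hat{\mathcal O}. \tag{3}$$

Regard $Y$ as a map to $\mathbb C^2$. By (R3), $Y\circ\pi=\delta V$ with $V$ nowhere zero. Since $\ell$ is large, $P_i=\pi+\delta\varepsilon_i$ with $\varepsilon_i=0$ on $D$. It follows that $Y\circ P_i=\delta V_i$, with $V_i=V$ on $D$.

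We can write $\exp(sY)(q)=q+sJ(s,q)Y(q)$, where $J$ is a holomorphic matrix and $J(0,q)=\mathrm{Id}$. Hence
$$\frac{\exp(sY)(P_i)-\pi}{\delta}=\varepsilon_i+sJ(s,P_i)V_i. \tag{4}$$
At $s=0$ and on $D$, the right side has $s$-derivative $V\neq0$. The implicit function theorem gives the following statement.

> **(U)** A germ $\hat s\in I\hat{\mathcal O}$ is determined by $[\hat s]_YP_i$, and it converges if $[\hat s]_YP_i$ does.

Since $P_j=[\hat s_i-\hat s_j]_YP_i$, the differences $\hat s_i-\hat s_j$ are holomorphic.

*Step 2: an analytic equation for the conjugacy.* Let $W$ be a small $2\times2$ matrix. Consider the equation
$$WV(m)=\varepsilon_i(m)+sJ(s,P_i(m))V_i(m). \tag{5}$$
By (4), this is the equation
$$\pi(m)+W\,Y(\pi(m))=\exp(sY)(P_i(m))$$
divided by $\delta$.

Fix $m_0\in D$, and choose linear coordinates on $\mathbb C^2$ with $V(m_0)=(1,0)$. Near $(m,W,s)=(m_0,0,0)$, the first component of (5) gives $s=\sigma_i(m,W)$. The second then becomes $r_i(m,W)=0$, with $\partial r_i/\partial W_{21}\ne0$. So $\{r_i=0\}$ is a smooth hypersurface. Both $r_i$ and $\sigma_i$ vanish on $D\times\{0\}$.

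Replacing $i$ by $j$ only translates $s$ by the holomorphic function $\hat s_i-\hat s_j$. The hypersurface germs therefore agree along $D\times\{0\}$. Since $D$ is compact, they define a closed hypersurface $Z\subset\pi^{-1}(B)\times B'$, for small balls $B\subset\mathbb C^2$ and $B'\subset\mathbb C^4$.

By Remmert's proper mapping theorem, $Z'=(\pi\times\mathrm{id})(Z)$ is analytic in $B\times B'$. Over $B\setminus\{0\}$ it is identified with $Z$.

*Step 3: approximation.* Since $\hat\Phi-\mathrm{id}$ vanishes to high order, we can write $\hat\Phi(p)=p+\hat W(p)Y(p)$ with $\hat W(0)=0$. By (3), the pair $(\hat W\circ\pi,\hat s_i)$ solves (5). Hence $r_i(m,\hat W\circ\pi)=0$.

If a holomorphic germ $R$ vanishes on $Z'$, its pull-back is a multiple of $r_i$. So $R(p,\hat W(p))=0$. Artin's theorem now gives a convergent $W(p)$, with $W(0)=0$, whose graph lies in $Z'$. Then $r_i(m,W\circ\pi)=0$ off $D$, and hence everywhere.

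Put $\Phi(p)=p+W(p)Y(p)$. This is a holomorphic diffeomorphism, and
$$\Phi\circ\pi=[s_i]_YP_i,\qquad s_i=\sigma_i(m,W\circ\pi)\in I.$$
By (U), $s_i-s_j=\hat s_i-\hat s_j$. The functions $\hat s_i-s_i$ thus form a global section of $I\hat{\mathcal O}$, which equals $\hat s\circ\pi$ for some $\hat s$ by (F1). We get $\hat\Phi=[\hat s]_Y\Phi$. By §2.2, $\Phi=[-\hat s]_Y\hat\Phi$ is an equivalence. ∎

## 5. Divergence forces integrability

### 5.1 One variable

Let $\hat\varphi\in\mathbb C[[z]]$, assumed in Problem A to be a formal diffeomorphism. Let $\Gamma(\hat\varphi)$ be the group of all $g\in\mathrm{Diff}(\mathbb C,0)$ such that
$$\text{(A)}\quad\hat\varphi\circ g\circ\hat\varphi^{-1}\text{ converges},\qquad\qquad\text{(B)}\quad\hat\varphi\circ g-\hat\varphi\text{ converges}.$$
The ambiguity of Section 3 does not change this group.

In Problem A the next lemma is classical (see [CM, IY]). We give a proof that covers both problems.

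**Lemma 6.** *If $\hat\varphi$ diverges, the subgroup $\Gamma_1\subset\Gamma(\hat\varphi)$ of elements tangent to the identity is cyclic.*

*Proof.* Let $g=z+cz^{k+1}+\cdots\in\Gamma_1$ with $c\ne0$. Take the $2k$ attracting and repelling sectors $S_j$ of $g$, with opening slightly less than $2\pi/k$. They carry Fatou coordinates $\tau_j\sim-1/(kcz^k)$, which satisfy $\tau_j\circ g=\tau_j+1$ and are asymptotic to a formal Fatou coordinate $\hat\tau$.

On $S_j$ there is a holomorphic function $\varphi_j$, asymptotic to $\hat\varphi$, that satisfies the same functional equation as $\hat\varphi$. It is constructed as follows.

* In Problem A, let $\tilde\tau_j$ be the corresponding Fatou coordinate of $\hat\varphi\circ g\circ\hat\varphi^{-1}$, with expansion $\hat\tau\circ\hat\varphi^{-1}$. Take $\varphi_j=\tilde\tau_j^{-1}\circ\tau_j$.
* In Problem B, let $p_N$ be the $N$-jet of $\hat\varphi$. The series $b_N=(\hat\varphi-p_N)\circ g-(\hat\varphi-p_N)$ converges and is $O(z^{N+k+1})$. On an attracting sector take $\varphi_j=p_N-\sum_{i\ge0}b_N\circ g^i$. The standard estimate $|g^i(z)|\le C|z|(1+i|z|^k)^{-1/k}$ shows that the sum is $O(z^{N+1})$. By telescoping, $\varphi_j$ is independent of $N$. On a repelling sector take $\varphi_j=p_N+\sum_{i\ge1}b_N\circ g^{-i}$.

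On the overlap of consecutive sectors, consider $\tilde\tau_j\circ\varphi_{j+1}-\tilde\tau_j\circ\varphi_j$ in Problem A, and $\varphi_{j+1}-\varphi_j$ in Problem B. This function is flat and $g$-invariant. So it is a convergent series, without constant term, in whichever of $e^{\pm2\pi i\tau_j}$ is small there. In Problem A its modulus is comparable to $|z|^{-k-1}|\varphi_{j+1}-\varphi_j|$.

Thus the jump $\varphi_{j+1}-\varphi_j$ is exponentially small of order $k$. The bisector of the overlap is a ray on which $cz^k\in i\mathbb R$. If the jump is not zero, then along this ray
$$|z|^k\log|\varphi_{j+1}-\varphi_j|\longrightarrow-\frac{2\pi r}{k|c|}\qquad\text{for some integer }r\ge1. \tag{6}$$

By §2.1, $\hat\varphi$ is $k$-summable, its sums are the $\varphi_j$, and its singular directions are among these bisectors. Since $\hat\varphi$ diverges, $k$ is the same for all $g\in\Gamma_1\setminus\{\mathrm{id}\}$. So $g\mapsto c$ embeds $\Gamma_1$ in $(\mathbb C,+)$.

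Divergence also gives a direction $\theta$ with a non-zero jump. This jump is the difference of the two lateral sums of $\hat\varphi$, so it does not depend on $g$. Hence $ce^{ik\theta}\in i\mathbb R$ for every $g$. By (6), $|c|$ is an integer multiple of a fixed positive number. So $\Gamma_1$ embeds as a discrete subgroup of a real line, and it is cyclic. ∎

**Lemma 7.** *If $\hat\varphi$ diverges, every finitely generated subgroup $\Gamma\subset\Gamma(\hat\varphi)$ preserves a formal quadratic differential $q(z)\,dz^2$ with a pole of order at least two.*

*Proof.* Suppose that $\Gamma\cap\Gamma_1$ is generated by $g\ne\mathrm{id}$. Write $g=\exp(v(z)\partial_z)$, with $v$ formal of order at least two. Each element of $\Gamma$ conjugates $g$ to $g^{\pm1}$, so it sends $v\partial_z$ to $\pm v\partial_z$. It therefore preserves $(dz/v)^2$.

Otherwise the multiplier embeds $\Gamma$ in $\mathbb C^*$. Then $\Gamma$ is either finite, or abelian with an element whose multiplier is not a root of unity. In both cases it is linear in some formal coordinate $w$, and it preserves $(dw/w)^2$. ∎

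We also need a uniqueness remark. *Two non-zero formal meromorphic quadratic differentials preserved by the same germ of infinite order are proportional.* Indeed, their ratio is an invariant Laurent series, and a germ preserving a non-constant Laurent series has finite order.

### 5.2 Construction of the factor

**Proposition 8.** *If no point of $D$ is good, then $\mathcal F$ is exceptional.*

*Proof.* Condition (E1) holds by Proposition 4. By Lemmas 1 and 3, all components are invariant, all corners are saddles, and all transverse series diverge. By (R2), every branch of $D$ at a singular point has non-zero eigenvalue.

*Step 1: a common transversal for each block.* A *block* is a maximal union of components connected through finite corners. For each component $D_j$ of a block, choose a transversal $\Sigma_j$, with transverse series $\hat\varphi_j$. Choose also paths from $\Sigma_j$ to the singular points of $D_j$.

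At a finite point $m\in D_j$, transport the first integral $F_m=x^py^q$ along the chosen path. This gives a finite map $F_{m,j}:\Sigma_j\to(\mathbb C,0)$, whose deck group is generated by the local holonomy.

There are a disc germ $\Delta$ and finite maps $\rho_j:\Delta\to\Sigma_j$ such that
$$F_{m,j}\circ\rho_j=F_{m,l}\circ\rho_l\qquad\text{at each finite corner } m=D_j\cap D_l. \tag{7}$$
To construct them, add the components one at a time, replacing $\Delta$ by a ramified cover when necessary. No compatibility condition arises, because the dual graph is a tree.

Define divergent series on $\Delta$ by
$$\text{(A)}\quad\hat\chi_j=(\hat\varphi_j\circ\rho_j)^{1/\deg\rho_j},\qquad\qquad\text{(B)}\quad\hat\chi_j=\hat\varphi_j\circ\rho_j.$$
We claim that they all agree up to the ambiguity. It suffices to check this at a finite corner $m=D_j\cap D_l$.

In Problem A, the holonomy of $Y_m$ is formally conjugate to that of $X_m$, so it has finite order. Thus $Y_m$ has a non-constant holomorphic first integral $F'$ vanishing at $m$. Since $F'\circ\tilde\Phi$ is a formal first integral of $X_m$, it equals $\hat\theta(F_m)$ for some series $\hat\theta$. Restricting to the two transversals and using (7) gives $\kappa_j(\hat\chi_j)=\kappa_l(\hat\chi_l)$, where $\kappa_j,\kappa_l$ are non-constant convergent series vanishing at $0$. They have the same order. Extracting a root of that order proves the claim.

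In Problem B, take $X_m=qx\partial_x-py\partial_y$. Its non-zero eigenvalues on monomials are integers. So $\tilde f$ is the sum of a convergent series and a formal series in $F_m$. The claim follows from (7).

*Step 2: a quadratic differential on each block.* By the claim, $\Gamma(\hat\chi_j)$ does not depend on $j$. By Lemma 1, it contains every lift through $\rho_j$ of every holonomy map of $D_j$. These lifts include the deck transformations of $\rho_j$.

A germ tangent to the identity has a unique lift tangent to the identity. So Lemma 6 gives (E3).

All these lifts together generate a finitely generated group. By Lemma 7, it preserves a quadratic differential on $\Delta$ with a pole of order at least two. This differential descends to a holonomy-invariant differential on each $\Sigma_j$. At a finite point $m$, it descends further through $F_{m,j}$ to a differential $q_m$. By (7), $q_m$ is the same for both components through a finite corner. All these differentials have poles of order at least two.

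Transport along the leaves now gives a transversely formal differential $Q$ on the regular part of the block, locally of the form $q(u)\,du^2$. It extends across each finite point as $F_m^*q_m$.

*Step 3: the other singular points.* Let $m$ be a singular point that is not finite. Let $\omega_m$ be the 1-form dual to $X_m$, and let $h$ be a formal integrating factor. Then $X_mh=h\operatorname{div}X_m$.

Along a branch $\{x=0\}$ of $D$, expand $h=\sum h_j(y)x^j$. The eigenvalue along the branch is non-zero, so each $h_j$ satisfies an equation
$$yh_j'+c_j(y)h_j=\text{a linear combination of the }h_i\text{ and }h_i'\text{ with }i<j.$$
The coefficients are holomorphic on a disc independent of $j$. Formal solutions of such regular singular equations converge on that disc. By induction, $h$ is transversely formal along each branch, so $h\in\hat{\mathcal O}_m$.

On each punctured branch, $(\omega_m/h)^2$ and $Q$ are both invariant under the local holonomy, which has infinite order. They are therefore proportional. The blocks form a tree, so we can rescale $Q$ on each block to make the constants agree at every corner. Then $Q$ is defined along all of $D$.

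*Step 4: descent.* Put $H=(\pi^*\omega)^2/Q$. Locally, $H$ is a holomorphic function times one of
$$\frac1{q(u)},\qquad \frac1{F_m^2\,q_m(F_m)},\qquad h^2,$$
where $q_m$ also denotes the coefficient of that differential. Each of these is a section of $\hat{\mathcal O}$. By (F1), $H$ comes from a non-zero formal series on $(\mathbb C^2,0)$. At a regular point, $\pi^*\omega/\sqrt H=\sqrt{q(u)}\,du$ is closed. Hence $2H\,d\omega=dH\wedge\omega$, which is (E2). ∎

### 5.3 Proof of Theorems A and B

Suppose $\mathcal F$ is not exceptional. By Propositions 8 and 4, every point is good. Proposition 5 gives Theorem A and the first assertion of Theorem B.

For the second assertion, suppose $D\hat\Phi\cdot X=Y\circ\hat\Phi$ with $Y$ holomorphic. Then $Y$ also has an isolated zero. By Theorem A, after an analytic change of coordinates in the target, we have $\hat\Phi=[\hat s]_Y\mathrm{id}$ and $X=UY$ with $U$ a holomorphic unit. Differentiating gives
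$$D\hat\Phi\cdot X=(U+X\hat s)\,Y\circ\hat\Phi.$$
So $X\hat s=1-U$. By the first assertion $\hat s$ converges, and hence so does $\hat\Phi$. ∎

## 6. Proof of Theorem C

The case $n=2$ follows from Theorem A. Let $n\ge3$, and let $\hat\Phi$ be a formal equivalence from $\mathcal F$ to $\mathcal G$. We apply Theorem A on a plane section, and then make a finite-dimensional reduction in the manner of Kuranishi.

By the transversality theorem of [MM], there are coordinates $(p,t)$, with $p=(x,y)$ and $t\in\mathbb C^{n-2}$, such that the restriction of $\omega$ to $\{t=0\}$ has an isolated zero. Write
$$\omega=a\,dx+b\,dy+\sum_j c_j\,dt_j.$$
Let $\omega_t$ be its restriction to the plane with parameter $t$, and write $\omega_0=a_0dx+b_0dy$. Fix $\mu$ with $(x,y)^\mu\subset(a_0,b_0)$.

### Step 1: $\omega_0$ has no quadratic integrating factor

Suppose $H_0$ is one, and put $R=\mathbb C[[x,y]]$. Over $R[1/a_0][[t]]$, the kernel of $\omega$ is spanned by the commuting fields
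$$Z_0=\partial_y-(b/a)\partial_x,\qquad Z_j=\partial_{t_j}-(c_j/a)\partial_x\quad(j\ge1).$$
Over the same ring, $d\omega=\alpha\wedge\omega$ for some 1-form $\alpha$. Since $d\alpha\wedge\omega=0$, the operators $L_j=Z_j-2\alpha(Z_j)$ commute. The equation $2H\,d\omega=dH\wedge\omega$ says that $L_jH=0$ for all $j\ge0$.

The equations with $j\ge1$ have a unique solution $H\in R[1/a_0][[t]]$ with initial value $H_0$. The series $L_0H$ solves them with initial value $0$, so it vanishes.

The same argument works over $R[1/b_0]$. The two solutions agree, by uniqueness over the fraction field of $R$. Their coefficients therefore lie in $R[1/a_0]\cap R[1/b_0]=R$. So $\omega$ has a quadratic integrating factor, contrary to the hypothesis.

Thus $\omega_0$ is non-exceptional, and
$$g\in\mathbb C[[x,y]],\quad g\,d\omega_0=dg\wedge\omega_0\quad\Longrightarrow\quad g=0. \tag{8}$$

### Step 2: normalization on the plane

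Pull $\mathcal G$ back by a high jet of $\hat\Phi$, and write $\eta=a'dx+b'dy+\sum c_j'dt_j$. We may then assume that $a'(p,0)$ and $b'(p,0)$ generate $(a_0,b_0)$. We may also assume that $\hat\Phi$ maps $\{t=0\}$ to a formal graph $t=\hat z(p)$, with $\hat z$ of order $l\ge2\mu$.

Write $\hat z_j=\alpha_j(p)a'(p,0)+\beta_j(p)b'(p,0)$, with $\alpha_j,\beta_j$ of order at least $l-\mu$. The formal field
$$Z=\sum_j\alpha_j(a'\partial_{t_j}-c'_j\partial_x)+\beta_j(b'\partial_{t_j}-c'_j\partial_y)$$
is tangent to $\mathcal G$ and has order at least $l-\mu+1$. So $\exp(-Z)$ preserves $\mathcal G$, and it maps the graph to a graph of order at least $2(l-\mu)+1>l$. Iterating and passing to the formal limit, we may assume that $\hat\Phi$ preserves $\{t=0\}$.

The field $Y=b'\partial_x-a'\partial_y$ is tangent to $\mathcal G$ and to the plane. By Theorem A, the restriction of $\hat\Phi$ to the plane is $[\hat s]_Y\Phi_0$, with $\Phi_0$ analytic. Replace $\hat\Phi$ by $[-\hat s]_Y\hat\Phi$, and change coordinates in the target by $\Phi_0^{-1}\times\mathrm{id}$. After multiplying $\eta$ by a unit, we have
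$$\eta|_{t=0}=\omega_0,\qquad \hat\Phi(p,t)=(p,0)+\hat v,\qquad\hat v=\sum_{l\ge1}\hat v_l .$$
Here $\hat v_l$ is homogeneous of degree $l$ in $t$, with coefficients in $\mathbb C[[p]]^n$.

### Step 3: an analytic family of candidates

Let $\eta_1,\dots,\eta_n$ be the coefficients of $\eta$. Define $A:\mathbb C\{p\}^n\to\mathbb C\{p\}$ by $Av=\sum\eta_i(p,0)v_i$. Its image contains $(x,y)^\mu$.

Let $N\subset\ker A$ be the module generated by the values along $\{t=0\}$ of the fields $\eta_i\partial_j-\eta_j\partial_i$. The quotient $\ker A/N$ is killed by the image of $A$, so it is finite-dimensional. Choose a vector space complement $K$ of $N$ in $\ker A$. By flatness of completion, the kernel of $A$ on formal series is $K\oplus\hat N$.

Take a small closed bidisc $\bar\Delta$, with distinguished boundary $T$, on which $\omega_0$ vanishes only at $0$. Let $\mathcal W$ be the Banach algebra of absolutely convergent Laurent series on $T$. Let $\mathcal B\subset\mathcal W$ be the subalgebra of power series, and let $\Pi:\mathcal W\to\mathcal B$ be the projection.

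If $\bar\Delta$ is small enough, then $K\subset\mathcal B^n$, and there is a bounded linear map $S:\mathcal B\to\mathcal B^n$ such that
$$ASf=f\qquad\text{whenever } f\in\mathcal B \text{ lies in the formal image of } A.$$
To construct $S$, write $f$ as a polynomial of degree less than $\mu$ plus $\sum_i x^iy^{\mu-i}f_i$, where $f_i\in\mathcal B$ depends linearly and boundedly on $f$. It then suffices to choose preimages of finitely many polynomials.

Near each point of $(\bar\Delta\setminus\{0\})\times\{0\}$, both foliations are transverse to the plane and induce the same foliation on it. Choose submersive first integrals $u$ of $\mathcal F$ and $u'$ of $\mathcal G$ that agree on the plane. Write $du|_{t=0}=e\,\omega_0$, with $e$ a unit, and put
$$\theta(p,w,t)=\frac{u'((p,0)+w)-u(p,t)}{e(p)}.$$
At $(w,t)=0$ this function vanishes, and its $w$-derivative is $A$. A different choice of $(u,u')$ multiplies $\theta$ by a function equal to $1$ at $(w,t)=0$.

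Cover $T$ by finitely many such charts, and take a smooth partition of unity $(\chi_i)$ on $T$ subordinate to them. Put
$$\Theta(v,t)(p)=\sum_i\chi_i(p)\,\theta_i(p,v(p),t).$$
The Taylor coefficients of $\chi_i\theta_i$ in $(w,t)$ have $C^2$ norms of at most geometric growth, and the $C^2$ norm on $T$ dominates the $\mathcal W$ norm. So $\Theta$ is a holomorphic map from a neighbourhood of $0$ in $\mathcal B^n\times\mathbb C^{n-2}$ to $\mathcal W$.

Consider the equation
$$v=\kappa+S\Pi\big(Av-\Theta(v,t)\big),\qquad\kappa\in K. \tag{9}$$
The right side has zero $v$-derivative at the origin. The implicit function theorem gives a holomorphic solution $v(\kappa,t)\in\mathcal B^n$. Uniqueness also holds for formal series in $t$ with coefficients in $\mathcal B^n$ and zero constant term.

### Step 4: moving $\hat\Phi$ into the family

We modify $\hat\Phi$ by flows tangent to $\mathcal G$ so that $\hat v=v(\hat\kappa(t),t)$ for a formal series $\hat\kappa$.

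Put $w=\hat v_1+\dots+\hat v_{l-1}$. Assume inductively that:

* the coefficients of $w$ lie in $\mathcal B^n$;
* $\theta(p,w,t)=O(t^l)$ on $\bar\Delta\setminus\{0\}$;
* $w$ solves (9) modulo terms of degree $l$, for some $\kappa=\kappa_1+\dots+\kappa_{l-1}$.

These conditions hold for $l=1$.

Let $-G$ be the degree $l$ part of $\theta(p,w,t)$. It is independent of the chart, because the lower terms vanish. Its coefficients are continuous on $\bar\Delta\setminus\{0\}$ and holomorphic in the interior, so they extend across $0$ by Hartogs' theorem. On $T$ they are coefficients of $-\Theta(w,t)$, so they belong to $\mathcal W$. Hence they belong to $\mathcal B$.

We claim that $A\hat v_l=G$. For $\sigma_v(p)=(p,0)+v(p)$, put
$$E(v,t)=\sigma_v^*\eta\wedge\omega_t,$$
a 2-form in $p$. Adding to $w$ a term $v_l$ of degree $l$ changes the degree $l$ part of $E$ by
$$\big(d(Av_l)+(\iota_{v_l}d\eta)|_{t=0}\big)\wedge\omega_0=d(Av_l)\wedge\omega_0-(Av_l)\,d\omega_0 .$$
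Here we used $\eta\wedge d\eta=0$.

Near any interior point $p\ne0$, choose a holomorphic $v_l$ with $Av_l=G$. Then $\theta(p,w+v_l,t)=O(t^{l+1})$, so $E(w+v_l,t)=O(t^{l+1})$. The degree $l$ part of $E(w,t)$ therefore equals $G\,d\omega_0-dG\wedge\omega_0$ throughout the open bidisc. Since $E(\hat v,t)=0$, the same formula holds formally with $A\hat v_l$ in place of $G$. Now (8) proves the claim.

It follows that the coefficients of $\hat v_l-SG$ lie in $K\oplus\hat N$. We remove the $\hat N$ part by operations $[s]_Z$, where $Z=\eta_i\partial_j-\eta_j\partial_i$ and $s$ is homogeneous of degree $l$ in $t$. Each operation changes $\hat v$ by $sZ(p,0)+O(t^{l+1})$, and keeps $\hat\Phi$ a formal equivalence.

We then have $\hat v_l=\kappa_l+SG$, where $\kappa_l$ has coefficients in $K$, and still $A\hat v_l=G$. So the three conditions hold for $l+1$. The modifications converge $t$-adically, and in the limit $\hat v=v(\hat\kappa(t),t)$.

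### Step 5: approximation

The Taylor coefficients in $p$ of $E(v(\kappa,t),t)$ generate an ideal of the Noetherian ring $\mathbb C\{\kappa,t\}$. This ideal vanishes on $\kappa=\hat\kappa(t)$. Artin's theorem gives a convergent solution $\kappa(t)$ with the same linear part as $\hat\kappa$. The map
$$\Phi(p,t)=(p,0)+v(\kappa(t),t)(p)$$
is holomorphic and has the same linear part as $\hat\Phi$. So it is a diffeomorphism.

The forms $\Phi^*\eta$ and $\omega$ are proportional on each plane $t=\text{const}$. Since $a$ and $b$ are coprime,
$$\Phi^*\eta=U\Big(\omega+\sum_j g_j\,dt_j\Big),$$
with $U$ and the $g_j$ holomorphic and $U(p,0)=1$.

Both $\omega$ and $\omega+\sum g_jdt_j$ are integrable. Subtracting the $dx\wedge dy\wedge dt_j$ components of the two integrability conditions gives
$$g_j\,d_p\omega_t=d_pg_j\wedge\omega_t.$$
If $g_j\neq0$, its lowest-order term in $t$ contradicts (8). Hence $\Phi^*\eta=U\omega$. ∎

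## 7. The square root is necessary

**Proposition 9.** *Let $\mathcal F_c$ be the germ at the origin defined by*
$$x^2\,\frac{dy}{dx}=x+xy-y^2+cx^2 .$$
*The germs $\mathcal F_0$ and $\mathcal F_{1/16}$ are formally but not analytically equivalent. Neither has a formal integrating factor.*

*Proof.* The substitution $x=s^2$, $y=sw$ gives the Riccati equation
$$s^2w'=2(1-w^2)+sw+2cs^2.$$
Its only singular points on the projective line $s=0$ are the saddle-nodes $w=\pm1$. Their weak separatrices give formal solutions $y_\pm=A\pm\sqrt x\,B$, with $A,B\in\mathbb C[[x]]$, $A(0)=0$ and $B(0)=1$. So the formal separatrices of $\mathcal F_c$ are $x=0$ and $(y-A)^2=xB^2$.

The foliation is defined by the closed form
$$\Omega=d\log\frac{y-y_+}{y-y_-}+2x^{-3/2}B\,dx .$$
There is a formal coordinate $\xi=x+\cdots$ with $\xi^{-3/2}d\xi=x^{-3/2}B\,dx$. Put $\zeta=\sqrt{\xi/x}\,(y-A)/B$. In the formal coordinates $(\xi,\zeta)$,
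$$\Omega=d\log\frac{\zeta-\sqrt\xi}{\zeta+\sqrt\xi}+2\xi^{-3/2}d\xi.$$
This does not depend on $c$, so all the $\mathcal F_c$ are formally equivalent.

For $c=1/16$ we have $y_\pm=x/4\pm\sqrt x$, so both separatrices converge. For $c=0$, the series $y_+$ is the asymptotic expansion of $x^2\frac{d}{dx}\log K_0(2/\sqrt x)$, where $K_0$ is the modified Bessel function. It diverges, because the Hankel series
$$\sum_j(-1)^j\frac{((2j-1)!!)^2}{j!\,16^j}\,x^{j/2}$$
diverges. So the two germs are not analytically equivalent.

Finally, suppose that $\omega/h$ is closed for a formal series $h$. Its ratio to $\Omega$ is a formal meromorphic first integral of the saddle-node at $w=1$, so it is a non-zero constant. This is impossible, since $\sqrt x\mapsto-\sqrt x$ changes the sign of $\Omega$ and fixes $\omega/h$. ∎
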